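# Brauer's k(B)-conjecture for large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $p_0$ such that, for every prime $p\ge p_0$, every $p$-block of every finite group has at most $|D|$ irreducible characters, where $D$ is a defect group.

## 1. Introduction

Let $B$ be a $p$-block of a finite group $G$ with defect group $D$. Write $k(B)$ and $l(B)$ for its numbers of irreducible ordinary and Brauer characters. Brauer's $k(B)$-conjecture asserts that $k(B)\le |D|$. The main known results are these.

* In general, $k(B)\le \frac14|D|^2+1$ (Brauer–Feit [BF]).
* The conjecture holds for $p$-solvable groups. Nagao [Nag] reduced this case to the $k(GV)$-problem. That problem was solved for large $p$ by Robinson and Thompson [RT], and its solution was completed by Gluck, Magaard, Riese and Schmid [GMRS].
* It holds for special defect groups. Sambale proved it for minimal non-abelian groups, for abelian groups with no elementary abelian direct summand of order $p^3$ [S1], and for abelian groups of rank at most $3$ [S3]. For abelian $2$-groups it follows from [KM], [Ru1] and the $p$-solvable case.
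* For $p\ge5$, a quasisimple group is not a minimal counterexample (Malle [Ma]).

The conjecture was not known for any single prime, and no bound linear in $|D|$ was known. It had also not been reduced to simple groups; see [Ma, §1] and [Mo, §4]. We prove the following.

**Theorem A.** *There is an absolute constant $p_0$ such that, for every prime $p\ge p_0$, every $p$-block $B$ of every finite group satisfies $k(B)\le|D|$.*

There is no hypothesis on $G$ or $D$. The proof uses the classification of finite simple groups. We have not computed $p_0$, and the conjecture remains open for the finitely many smaller primes.

Two ingredients are of independent interest. The first is a form of the non-coprime $k(GV)$-problem (compare [GT]).

**Theorem B.** *Let $p\ge p_0$, let $V$ be a finite $\mathbb F_p$-space, and let $H\le \mathrm{GL}(V)$ be completely reducible. Then $k(V\rtimes H)\le |V|\,|H|_p$.*

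The second continues the Cartan matrix method of [S1] and holds for all primes.

**Theorem C.** *If $D$ is abelian and some $B$-subsection $(z,b_z)$ satisfies $2\,l(b_z)^2\le p$, then $k(B)\le|D|$.*

Sections 2–6 develop the tools. Section 7 reduces Theorem A to $p'$-extensions of one quasisimple group, and Section 8 treats those groups.

Some ideas come from earlier work. Counting fixed classes of normal subgroups was proposed for the $k(GV)$-problem by Keller [Ke]. Step 1 of the reduction extends Navarro's treatment of central $p$-subgroups [N2]. Step 5 uses the idea of Rizo's $\theta$-blocks [Ri]. Section 8 follows Malle [Ma] in using [BDR] and [En], and follows Ruhstorfer [Ru2] in deducing stability under automorphisms from independence of the parabolic subgroup.

**Conventions.** Blocks are taken over a large enough complete discrete valuation ring $\mathcal O$ of characteristic $0$, with algebraically closed residue field $\mathbb F$ of characteristic $p$. Morita equivalences preserve $k(B)$ and $|D|$. We use standard block theory [N1] freely.

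In Sections 3, 6, 7 and 8, $p$ exceeds an absolute constant, which is enlarged finitely many times. Constants in $O(\cdot)$ are absolute, and $o(1)$ tends to $0$ uniformly as $p\to\infty$. We use three known facts repeatedly.

* **(F1)** A $p$-solvable group $X$ with $O_{p'}(X)=1$ has $k(X)\le|X|_p$ [Nag, GMRS].
* **(F2)** A subgroup of $S_n$ has at most $2^n$ conjugacy classes [LP]. A solvable section of $S_n$ has order at most $3^n$ (apply [Di] to a minimal subgroup mapping onto it).
* **(F3)** Let $p$ be large and let $S\ne \mathrm{PSL}_2(p^f)$ be simple of Lie type in characteristic $p$. Every covering group $L$ of $S$ satisfies $2k(L)|\mathrm{Out}(S)|\le|S|_p$. Indeed, in rank $r\ge2$ over $\mathbb F_q$ we have $k(L)\le 27.2\,q^r$ [FG, Theorem 1.1], $|S|_p\ge q^{r(r+1)/2}$ and $|\mathrm{Out}(S)|=O(r\log q)$.

## 2. Counting lemmas

Let a finite group $H$ act on a finite set $X$. For $K\trianglelefteq H$ and $g\in H$, let $k_g(X,K)$ be the number of $K$-orbits on
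$$\{(x,y)\in X\times gK: yx=x\}.$$
We omit $g$ if $g\in K$, and omit $X$ if it is a point. The number $k_g(K)$ equals the number of $g$-invariant classes of $K$. Hence
$$k_g(X,K)=\sum_x k_{g_x}(K_x)\le k(X,K),\tag{2.1}$$
where $x$ runs over representatives of the $g$-stable $K$-orbits and $g_x\in gK$ fixes $x$. For a group $A$ acting on $X$, put $\sigma(X,A)=\sum_{a\in A}|X^a|$.

**Lemma 2.1.** *Let $N\le K$ be normal in $H$.*

*(a) Let $f:X\to X'$ be an $H$-map, with $N$ acting trivially on $X'$. Then*
$$k_g(X,K)\le k_g(X',K/N)\cdot\max k_y(f^{-1}(x'),N),$$
*the maximum being over $x'\in X'$ and $y\in gK$ fixing $x'$.*

*(b) Let $X\subseteq\mathrm{Irr}(N)$ be $H$-stable, and let $Y$ be the set of irreducible characters of $K$ over $X$. Then $|Y^g|\le k_g(X,K/N)$.*

*(c) Suppose that $X=\prod X_i$ and $K\le\prod A_i$, where $A_i$ acts on $X_i$. Suppose that $g$ acts compatibly on both products, permuting the factors. Then $k_g(X,K)\le\prod_i\sigma(X_i,A_i)$, with one index $i$ taken from each cycle of $g$.*

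*Proof.* (a) Consider the map $(x,y)\mapsto(f(x),yN)$. Its fibre over $(x',yN)$ consists of $k_y(f^{-1}(x'),N)$ orbits of $N$.

(b) By (2.1) and the Clifford correspondence, we may assume $X=\{\theta\}$. Extend each $\chi\in Y^g$ to $\langle K,g\rangle$ and restrict it to $gK$. The resulting functions are nonzero, orthogonal and $K$-invariant. On a coset $yN$, each is a scalar multiple of a fixed extension of $\theta$ to $\langle N,y\rangle$. So they lie in a space of dimension at most $k_g(K/N)$.

(c) By Burnside's lemma, $k_g(X,K)$ is the average over $y\in gK$ of the number of pairs $(x,a)\in X^y\times C_K(y)$ with $ax=x$. Such a pair is determined by its coordinates at one index in each cycle. ∎

In particular, $k(X,H)\le k(X,N)k(H/N)$ for $N\trianglelefteq H$.

**Lemma 2.2.** *Let $P\le \mathrm{Sym}(\Delta)$ act on a finite set $Y$, where $\Delta$ is finite. Suppose that $|Y^g|\le M\,9^{-|\mathrm{supp}\,g|}$ for all $g\in P$, with supports taken in $\Delta$. Then $k(Y,P)\le M$.*

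*Proof.* Choose $S\subseteq\Delta$ at random, including each point independently with probability $1/3$. Let $P_S$ be the group of elements supported in $S$. By Burnside's lemma,
$$k(Y,P)=\frac1{|P|}\sum_{gh=hg}|Y^g\cap Y^h|\le\frac M{|P|}\sum_{gh=hg}3^{-|\mathrm{supp}\,g\,\cup\,\mathrm{supp}\,h|}=M\,\mathbb E\!\left[\frac{k(P_S)}{|P:P_S|}\right].$$

Reveal $S$ as follows. Start with $Q=P$. While $Q$ moves an unrevealed point, reveal whether the first such point lies in $S$. If it does not, replace $Q$ by the stabilizer of that point.

Suppose that at the end we have revealed $i$ points in $S$ and $j$ points outside $S$. Then $Q=P_S$, this group moves at most $i$ points, and $|P:Q|\ge2^j$. By (F2), $k(P_S)/|P:P_S|\le2^{i-j}$. Each step multiplies $2^{i-j}$ by a factor of conditional mean $\frac13\cdot2+\frac23\cdot\frac12=1$. Hence $\mathbb E[2^{i-j}]=1$. ∎

## 3. Proof of Theorem B

Since $k(V,H)=k(V^*\rtimes H)$, it suffices to prove
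$$k(V,H)\le|V||H|_p\tag{3.1}$$
for all completely reducible $H\le\mathrm{GL}(V)$.

For a finite group $X$, put $\kappa(X)=\prod_S\max(1,k(S)/|S|_p)$, where $S$ runs over the composition factors with multiplicity. Every subnormal subgroup $Y$ of $X$ satisfies $k(Y)\le\kappa(X)|Y|_p$.

### Primitive groups

Let $H\le\mathrm{GL}(V)$ be irreducible and primitive, and let $Z$ be a maximal abelian normal subgroup. Then $Z$ spans a field $\mathbb F_q$. With $d=\dim_{\mathbb F_q}V$, we have $H\le\Gamma\mathrm L_d(q)$ and $H_0:=C_H(Z)=H\cap\mathrm{GL}_d(q)$.

Put $J=F^*(H_0)$ and $F=F(H_0)$. Maximality of $Z$ gives $C_{H_0}(J)=Z(J)=Z(F)=Z$. It also shows that $F$ has class at most $2$, since otherwise the penultimate nontrivial term of its lower central series would be abelian and noncentral.

Let $S_1,\dots,S_t$ be the components of $H_0$, with simple quotients $\bar S_j$. An absolutely irreducible constituent of $V|_J$ is faithful and is a tensor product. Thus $d_0d_1\cdots d_t\le d$, where $d_0^2=|F:Z|$ and, for $j\ge1$, $d_j\ge2$ is the degree of an irreducible representation of $S_j$. Let $n$ be the largest degree of an alternating group among the $\bar S_j$, or $n=1$ if there is none. Then $n=O(d)$.

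**Lemma 3.1.** *If $d\ge2$, then $\log\kappa(H/Z)\le o(1)\,d^{1/20}\sqrt n\,\log q$. In particular, $\kappa(H/Z)\le|V|^{1/8}$.*

*Proof.* The group $H/ZS_1\cdots S_t$ has order at most
$$\log_2q\cdot|C_{\mathrm{Aut}(F)}(Z)|\cdot t!\cdot\prod_j|\mathrm{Out}(\bar S_j)|.$$
The second factor is at most $|\mathrm{Aut}(F/Z)|\,|\mathrm{Hom}(F/Z,Z)|$, and $t\le\log_2d$. So the second and third factors have logarithm $O(\log^2d)$.

The logarithm of $\kappa(\bar S_j)|\mathrm{Out}(\bar S_j)|$ is bounded as follows.

* For alternating groups it is $O(\sqrt n)$.
* For groups of Lie type in characteristic $p$ it is $O(\log d+\log\log q)$. Here $\kappa(\bar S_j)=1$, $|\mathrm{Out}(\bar S_j)|=O(\log|\bar S_j|)$ and $|\bar S_j|\le q^{d^2}$.
* Otherwise it is $O(\log^2d_j)$, because the Landazuri–Seitz bounds [KL, §5.3] give $\log|\bar S_j|=O(\log^2d_j)$.

Hence $\log\kappa(H/Z)=O\big(\log d\,(\log d+\log\log q+\sqrt n)\big)$. Since $q\ge p$, the lemma follows. ∎

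### The induction

Take a counterexample to (3.1) with first $|V|$ and then $|H|$ minimal. By (F1), $H$ is not $p$-solvable, so $|H|_p\ge p$. Every proper normal subgroup $N$ satisfies (3.1), and therefore
$$k(H/N)>|H/N|_p.\tag{3.2}$$

**$V$ is irreducible.** Suppose $V=V_1\oplus V_2$ nontrivially, and put $N=C_H(V_2)$. Lemma 2.1(a) gives $k(V,H)\le k(V_2,H/N)k(V_1,N)\le|V||H|_p$.

**$V$ is primitive.** Otherwise write $V=\bigoplus W_i$, with at least two summands, such that the stabilizer of $W_i$ induces an irreducible primitive group $H_i$ on it. Choose conjugate maximal abelian normal subgroups $Z_i$ of the $H_i$, with parameters $q,d$ as above. Put $m=|W_i|=q^d$.

Let $K$ be the kernel of the action on the summands, and let $g\in H$ move $s$ summands. We claim that
$$k_g(V,K)\le|V||K|_p\,9^{-s}.\tag{3.3}$$
For $s=0$ this holds by minimality. For $s>0$, let $V'$ be the sum of the moved summands and let $\bar K=K/C_K(V')$. Apply Lemma 2.1(a) to the projection onto $V'$, and apply minimality to $C_K(V')$ acting on the other summands. It remains to show that $k_g(V',\bar K)\le|\bar K|_p(m/9)^s$.

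If $d=1$, then $\sigma(W_i,H_i)\le2q\log_pq\le(q/9)^2$, and Lemma 2.1(c) applies.

If $d\ge2$, put $Z'=\bar K\cap\prod Z_i$. For $y\in g\bar K$ we have $|C_{V'}(y)|\le m^{s/2}$ and $k_y(Z')=|C_{Z'}(y)|\le q^{s/2}\le m^{s/4}$. The group $\bar K/Z'$ has a normal series with $s$ factors, each isomorphic to a subnormal subgroup of $H_1/Z_1$. By Lemmas 2.1(a) and 3.1,
$$k_g(V',\bar K)\le k(\bar K/Z')\,m^{s/4}m^{s/2}\le|\bar K|_p\,m^{7s/8}.$$
This proves (3.3).

Now let $Y=\mathrm{Irr}(V^*\rtimes K)$. Lemma 2.1(b) gives $|Y^g|\le k_g(V,K)$ and $k(V,H)\le k(Y,H/K)$. So (3.3) and Lemma 2.2 give $k(V,H)\le|V||K|_p$, a contradiction.

We now use the notation for primitive groups. As $H$ is not solvable, $d\ge2$. Every $\bar S_j$ of Lie type in characteristic $p$ is some $\mathrm{PSL}_2(p^f)$. Otherwise, by (F2) and (F3), the centralizer of the product of the conjugates of $S_j$ would violate (3.2).

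For a linear map $g$, let $\nu(g)$ be the codimension of its largest eigenspace over the algebraic closure. Fix a sufficiently large absolute constant $n_0$.

**Case 1: $n>\max(n_0,d^{3/5})$.** Since $(n-2)^2>d$, the component of degree $n$ is normal in $H$. Its representations on $V$ have degree less than $n^{5/3}$. So it is $A_n$, and it acts by copies of the fully deleted permutation module $U$ ([Ja], [KL, §5.3]). Thus $V=U\otimes_{\mathbb F_p}W$ and $H\le S_n\times\mathrm{GL}(W)$. The image $H_W$ of $H$ in $\mathrm{GL}(W)$ is irreducible and primitive. Put $K=H\cap\mathrm{GL}(W)$, a normal subgroup of $H_W$.

Let $g\in H$ project to a permutation $\pi$ moving $s>0$ points, and let $\nu=\nu(\pi|_U)$. Then $\nu\ge\max(1,s/2-2)\ge s/6$. Triangularizing the second tensor factor shows that $|C_V(y)|\le|V||W|^{-\nu}$ for $y\in gK$. Hence
$$k_g(V,K)\le k(K)|V||W|^{-\nu}.$$

If $H_W$ is not solvable, Lemma 3.1 gives $k(K)\le|K|_p|W|^{1/2+1/8}$. So $k_g(V,K)\le|V||K|_p\,p^{-s/16}$. Thus (3.3) holds, and we get a contradiction as before.

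If $H_W$ is solvable, then $n\ge p$, because $H$ is not $p$-solvable. Also $k(K)\le k(W,K)\le|W||K|_p$. Summing over the classes of $H/K\in\{A_n,S_n\}$ gives
$$k(V,H)\le|V||K|_p\sum_{s\ge0}2^s\min(1,p^{3-s/2})=O(|V||K|_p).$$
This is less than $|V||H|_p$, a contradiction.

**Case 2: $n\le n_0d^{3/5}$.** Let $g\in H_0\setminus Z$, and choose $x\in J$ with $y=[g,x]\ne1$. Either $y$ or some $[y,x']$ with $x'\in J$ is a nontrivial element of $Z$ or a noncentral element of a component $S_j$. Call this element $u$. Then $\dim_{\mathbb F_q}[V,u]\le4\nu(g)$.

If $u\in Z$, then $[V,u]=V$. Otherwise $S_j$ is generated by at most $\log_2|\bar S_j|$ conjugates of $u$, and by $O(1)$ conjugates if $\bar S_j=\mathrm{PSL}_2(p^f)$ [GS]. In every case $O(d^{3/5}\log d)$ conjugates suffice. Since $V|_J$ is homogeneous, $[V,S_j]=V$.

It follows that $d^{7/20}=O(\nu)$, where $\nu\ge1$ is the minimum of $\nu(g)$ on $H_0\setminus Z$. By Lemma 3.1, $2d\,\kappa(H/Z)\le q^{\nu/2}$.

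Now $k(V,H)\le\sum_g|C_V(g)|$, summed over class representatives. We split this sum into three parts.

* The classes in $Z$ contribute at most $2|V|$.
* For $g\in H_0\setminus Z$ we have $\sum_{z\in Z}|C_V(zg)|\le2d\,q^{d-\nu}$. These classes contribute at most $k(H/Z)\,2d\,q^{d-\nu}\le|V||H|_p\,q^{-1/2}$.
* For $g\notin H_0$ we have $|C_V(g)|\le|V|^{1/2}$, and $gZ$ consists of at most $\sqrt q$ orbits of $Z$. These classes contribute at most $|H|_p|V|^{7/8}$.

As $|H|_p\ge p$, the total is less than $|V||H|_p$. This proves Theorem B. ∎

## 4. Proof of Theorem C

The subsection is major, since $D$ is abelian. Let $l=l(b_z)$, let $C$ be the Cartan matrix of $b_z$, and put $Q=|D|C^{-1}$. This matrix is integral and positive definite. It has rank one modulo $p$, because $|D|$ occurs exactly once as an elementary divisor of $C$.

Write $\langle x,y\rangle=xQ\bar y^{\mathrm T}$. Choose $0\ne\rho\in\mathbb Z^l$ with $m=\langle\rho,\rho\rangle$ minimal. Brauer proved that $k(B)\le l|D|/m$ [S2, Theorem 4.4], so we may assume $m<l$.

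For $\chi\in\mathrm{Irr}(B)$, let $d_\chi\in\mathbb Z[\zeta]^l$ be its row of generalized decomposition numbers, where $\zeta$ has the same order as $z$. Every $\chi$ has height zero [KM]. Hence $\langle d_\chi,d_\chi\rangle$ is a unit of $\mathcal O$ [S2, Proposition 1.36]. Put
$$f_\chi=\langle d_\chi,\rho\rangle,\qquad \Delta_\chi=m\langle d_\chi,d_\chi\rangle-|f_\chi|^2 .$$
The orthogonality relation $\sum_\chi\bar d_\chi^{\mathrm T}d_\chi=C$ gives
$$\sum_\chi|f_\chi|^2=m|D|,\qquad\sum_\chi\Delta_\chi=m(l-1)|D|.$$

If totally nonnegative algebraic integers sum to a rational number $N$, then at most $N$ of them are nonzero. Indeed, the conjugates of each nonzero one have mean at least $1$.

The number $\Delta_\chi$ is a Gram determinant, so it is totally nonnegative. It lies in $p\mathbb Z[\zeta]$, because all $2\times2$ minors of $Q$ are divisible by $p$.

If $m=1$, this divisibility shows that every $f_\chi$ is nonzero. Hence $k(B)\le\sum|f_\chi|^2=|D|$.

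Let $m\ge2$. At most $m(l-1)|D|/p$ characters have $\Delta_\chi\ne0$. For each of the others, $d_\chi=a_\chi\rho$ with $0\ne a_\chi\in\mathbb Z[\zeta]$, since $\rho$ is primitive. Then $f_\chi=ma_\chi$, so there are at most $|D|/m$ such characters. Therefore $k(B)\le|D|(1/2+l^2/p)\le|D|$. ∎

## 5. Clifford theory

Let $N\trianglelefteq H$ and let $b$ be an $H$-stable block of $N$. Let $H[b]$ be the normal subgroup of elements acting on $\mathcal ONb$ as inner automorphisms, and put $A=H/H[b]$.

Let $(D,e)$ be a maximal $b$-Brauer pair. Let $W\trianglelefteq\widetilde W$ be the images of $N_N(D,e)$ and $N_H(D,e)$ in $\mathrm{Out}(D)$. The next lemma collects results due essentially to Dade and Puig.

**Lemma 5.1.**

*(a) The idempotent of every block of $H$ covering $b$ lies in $\mathcal OH[b]$.*

*(b) Suppose that $H=H[b]$, and that some subgroup of $C_H(N)$ maps isomorphically onto a Sylow $p$-subgroup of $H/N$. Then $\mathcal OHb\cong\mathcal ONb\otimes\mathcal O_\alpha[H/N]$, where the cocycle $\alpha$ takes values in $p'$-roots of unity.*

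*(c) Suppose that $H/NC_H(N)$ is a solvable $p'$-group. Then $\widetilde W$ is a $p'$-group and $\overline W=\widetilde W/W'$ is solvable. Moreover $|A|\le|\overline W|$ and $\exp A\le(\exp\overline W)^2$.*

*(d) If $H/N$ is a $p'$-group and $B$ covers $b$, then $k(B)\le|A|k(b)$ and $l(b)/|A|\le l(B)\le|A|l(b)$.*

*Proof.* Part (a) is in [Da].

(b) The algebra $\mathcal OHb$ is the tensor product over $Z(\mathcal ONb)$ of $\mathcal ONb$ and its centralizer. The centralizer is a twisted group algebra of $H/N$ over the local ring $Z(\mathcal ONb)$. The unit group of that ring is $\mathbb F^\times\times(1+J)$, where $J$ is the radical, and $1+J$ is uniquely divisible by integers prime to $p$. The cohomology class vanishes on a Sylow $p$-subgroup. So its component in $1+J$ vanishes.

(c) We have $H=NN_H(D,e)$. The inertial quotient $W$ is a $p'$-group, and $\widetilde W/W$ is a quotient of $H/NC_H(N)$. Let $A_0$ be the image of $C_H(D)\cap N_H(D,e)$ in $A$. Then $A/A_0$ is a quotient of $\widetilde W/W$.

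Up to conjugation by a $D$-fixed unit, an element of $C_H(D)\cap N_H(D,e)$ fixes a source idempotent belonging to $e$. It then induces an automorphism of the source algebra that fixes $D$ elementwise. Puig's theorem says that such automorphisms, modulo inner ones, form a subgroup of $\mathrm{Hom}(W,\mathbb F^\times)\cong W/W'$ ([Pu, 14.9]; see also [BKL, §1]). So $A_0$ embeds in $W/W'$, and both bounds follow.

(d) By (b), every block of $H[b]$ covering $b$ is Morita equivalent to $b$. Now apply Clifford's theorem to $H[b]\trianglelefteq H$. ∎

By the Fong–Reynolds theorem, (d) also applies to a non-stable block $b$, with $A$ defined from its stabilizer. The next lemma uses the crossed product method of [Kü].

**Lemma 5.2.** *Let $c$ be a block of a finite group $N$, and let $\mathcal R$ be a crossed product of $\mathcal ONc$ with a solvable $p'$-group $X$. Suppose that, up to inner automorphisms of $\mathcal ONc$, each $x\in X$ acts as an automorphism of the group $N$. Then every block of $\mathcal R$ is isomorphic to a block of a finite group $N\rtimes\hat Y$, with $\hat Y$ a solvable $p'$-group.*

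*Proof.* Consider the pairs $(x,\gamma)\in X\times\mathrm{Aut}(N)_c$ whose entries induce the same outer automorphism of $\mathcal ONc$. They form a group mapping onto $X$. Let $Y$ be a minimal subgroup mapping onto $X$. The kernel lies in $\Phi(Y)$, so $Y$ is a solvable $p'$-group.

Pull $\mathcal R$ back to a crossed product $\mathcal R'$ with $Y$. Averaging over the kernel gives a central idempotent, which exhibits $\mathcal R$ as a direct factor of $\mathcal R'$.

Choose homogeneous units of $\mathcal R'$ that induce exactly the automorphisms $\gamma$. Their factor set takes values in $Z(\mathcal ONc)^\times$. As in Lemma 5.1(b), we can arrange that its values are $p'$-roots of unity. It then defines a central $p'$-extension $\hat Y$ of $Y$, and $\mathcal R'$ is a direct factor of $\mathcal O[N\rtimes\hat Y]$. ∎

## 6. Automorphisms of blocks of quasisimple groups

Let $L\trianglelefteq H$ be quasisimple with $p\nmid|Z(L)|$. Let $b$ be an $H$-stable block of $L$ with defect group $D\ne1$. Assume that $H/LC_H(L)$ is a $p'$-group; it is solvable by the classification. Define $A$, $\widetilde W$ and $\overline W$ as in Section 5.

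Since $p$ is large and divides $|L|$, the group $L/Z(L)$ is alternating or of Lie type, with no exceptional multiplier. The known structure of outer automorphism groups gives:

**(6.1)** $A$ has a normal subgroup $A_1$ that is cyclic or of order at most $24$, such that $A/A_1$ is abelian with a cyclic subgroup of index at most $2$.

Suppose $L$ is of Lie type in characteristic different from $p$. Then $L$ is a central quotient of $\hat L=\mathbf G^F$, with $\mathbf G$ simple and simply connected. Let $\hat b$ be the block dominating $b$. It has a defect group $\hat D$ with $\hat D/Z(\hat L)_p\cong D$.

**Small rank** means that $\mathbf G$ has rank at most $8$. Then $D$ is abelian of rank at most $8$, so $\widetilde W$ is a $p'$-subgroup of $\mathrm{GL}_8(p)$. By Jordan's theorem it has an abelian normal subgroup of bounded index. That subgroup has a regular orbit on $D$. Hence
$$|\widetilde W_z|=O(1)\ \text{ for some } z\in D,\qquad |\widetilde W|=O(|D|).\tag{6.2}$$

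**Large rank** means rank at least $9$. Then $\hat L$ is $\mathrm{SL}^\epsilon_n(q)$, a symplectic group or a spin group. Here $\epsilon=-1$ denotes the unitary case, and in characteristic $2$ we regard type B as type C.

Let $V$ be the natural module, $I$ its full isometry group, and $\Omega$ the image of $\hat L$ in $I$. The kernel of $\hat L\to\Omega$ has order at most $2$, and we identify $p$-subgroups with their images. The prime $p$ divides $|I:\Omega|$ only in type A with $p\mid q-\epsilon$.

The group $\hat D$ is a Sylow $p$-subgroup of $C_{\hat L}(x)$ for some $p'$-element $x$. For the principal block we take $x=1$. Choose a Sylow $p$-subgroup $D^+\ge\hat D$ of the centralizer in $I$ of the image of $x$. Then $\hat D=D^+\cap\Omega$, and $D^+/\hat D$ is cyclic.

**Lemma 6.1.** *In large rank there are a decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_w$ and a normal subgroup $T=T_1\times\dots\times T_w$ of $D^+$ with the following properties.*

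*(a) Each $T_j$ is cyclic and nontrivial. It acts fixed-point-freely on $V_j$ and trivially on the other summands. The group $D^+/T$ permutes $V_1,\dots,V_w$ faithfully.*

*(b) $T\cap\hat D$ is the unique maximal abelian normal subgroup of $\hat D$. A $p'$-automorphism of $\hat D$ that is trivial on $U=\Omega_1(T\cap\hat D)$ is trivial.*

*(c) The nontrivial weights of $U$ on $V$ determine at most $w$ lines in the $\mathbb F_p$-space $\mathrm{Irr}(U)$, and these lines span it. Every automorphism of $\hat L$ normalizing $\hat D$ permutes these lines.*

*Proof.* (a) Let $U^+$ be a maximal elementary abelian normal subgroup of $D^+$, and put $V_0=C_V(U^+)$. Let $V_1,\dots,V_w$ be the nonzero fixed spaces on $[V,U^+]$ of the subgroups of index $p$ in $U^+$. These summands are $x$-invariant, and they are mutually orthogonal if there is a form.

Take a normal subgroup of $D^+$ that preserves every summand. The product of its projections to the summands is a $p$-subgroup of $I$ that centralizes $x$ and is normalized by $D^+$. It therefore lies in $D^+$.

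Thus $U^+$ is the product of its $w$ nontrivial projections, each of order $p$. Also $T=C_{D^+}(U^+)$ is the kernel of the action on the summands, and it is the product of its projections $T_0,\dots,T_w$. Alperin's theorem [Hu, III.12.1] gives $\Omega_1(T)=U^+$. So $T_0=1$ and each other $T_j$ is cyclic.

(b) An element $y\in\hat D\setminus T$ has a Jordan block of size at least $p$ on $U^+$, and $[U^+,y]\le U$. Hence $[U,y,y]\ne1$, so $y$ lies in no abelian normal subgroup of $\hat D$. This also gives $C_{\hat D}(U)=T\cap\hat D$. The second assertion follows by coprime action.

(c) Each nontrivial weight factors through one $\Omega_1(T_j)$, and $U$ acts faithfully. An automorphism of $\hat L$ takes $V$ to a Galois twist of $V$ or of its dual. These operations preserve the set of lines. ∎

**Lemma 6.2.** *In all cases $|A|\le|D|^{3/2}$. In large rank, also $|A|\le48(3^wp)^4$.*

*Proof.* For alternating groups and in characteristic $p$, we have $|\mathrm{Out}(L)|\le|D|$. In the latter case this uses the fact that blocks of positive defect have full defect [CE, Theorem 6.18]. In small rank, use (6.2) and Lemma 5.1(c).

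In large rank, the automorphisms of $U$ fixing all the lines are simultaneously diagonalizable. By Lemma 6.1, $\widetilde W$ therefore has an abelian normal subgroup of exponent dividing $p-1$ whose quotient is a section of $S_w$. This abelian subgroup has a regular orbit on $D/\Phi(D)$. By (F2),
$$|\overline W|\le3^w|D|,\qquad \exp\overline W\le3^wp.$$
Moreover $|D|\ge\max(p,p^{w-2})\ge p^{w/3}$, so $3^w\le|D|^{1/2}$. Finally, (6.1) gives $|A|\le48(\exp A)^2$. Both claims follow from Lemma 5.1(c). ∎

## 7. Reduction to one component

Let $\mathfrak n(G)$ be the product of the orders of the non-abelian composition factors of $G$. It does not increase on passing to sections. Order finite groups lexicographically by
$$\big(\mathfrak n(G),\ |G:O_{p'}(Z(G))|\big).$$
Let $(G,B)$ be a minimal counterexample to Theorem A, and put $Z=O_{p'}(Z(G))$.

By the Fong–Reynolds theorem, $B$ covers a unique block $B_N$ of each $N\trianglelefteq G$. It has defect group $D\cap N$. If $B_N$ has defect zero, then $N\le Z$. Otherwise Fong's second reduction would give a smaller counterexample in a central $p'$-extension of $G/NZ$. In particular $O_{p'}(G)=Z$.

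Recall that if $B$ is the only block covering $B_N$, then $|D|=|D\cap N||G/N|_p$.

**Step 1. $O_p(G)=1$.**

Suppose that $V$ is a minimal normal $p$-subgroup, and put $C=C_G(V)$. Then $B$ is the only block covering $B_C$.

The group $V$ acts by translation on the space spanned by $\mathrm{Irr}(B_C)$. It permutes the basis indexed by the columns $(u,\varphi)$ of the generalized decomposition matrix, by $(u,\varphi)\mapsto(vu,\varphi)$. In a permutation module, no linear character occurs more often than the trivial one. So for each $\lambda\in\mathrm{Irr}(V)$,
$$|\mathrm{Irr}(B_C\mid\lambda)|\le|\mathrm{Irr}(B_C\mid1_V)|\le|D\cap C|/|V|.$$
The last inequality is minimality, applied to the unique block of $C/V$ dominated by $B_C$. By Lemma 2.1 and (3.1),
$$k(B)\le k(\mathrm{Irr}(B_C),G/C)\le\frac{|D\cap C|}{|V|}\,k(\mathrm{Irr}(V),G/C)\le|D\cap C||G/C|_p=|D|.$$
This is a contradiction.

It follows that $F^*(G)=ZE$, where $E=L_1\cdots L_t$ is the product of the components and $t\ge1$. Each $L_i$ has $p'$-centre. Write $B_E=\bigotimes b_i$. Each $b_i$ has a defect group $D_i\ne1$, since otherwise $B$ would cover a block of defect zero of the normal closure of $L_i$. Put $D_E=D\cap E=\prod D_i$.

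Let $K$ be the kernel of the action of $G$ on the components. Then $K/E$ is solvable. Define $R$ by $R/E=O_{p'}(K/E)$.

**Step 2. $|D|=|D_E||G/R|_p$ and $k(K/R)\le|K/R|_p$.**

The inequality is (F1). Let $Q/R=O_p(K/R)$. Then $B_Q$ is the only block of $Q$ covering $B_R$, and $Q=R(D\cap Q)$. Since $Q/R$ contains its centralizer in $K/R$, we have $C_K(D\cap Q)\le Q$. So $B_K$ is the only block of $K$ covering $B_Q$. Finally $C_G(D_E)\le K$, since every $D_i\ne1$. So $B$ is the only block covering $B_K$, and the equality follows.

**Step 3. Let $A_i=R/R[b_i]$. If $t\ge2$, then $\sigma(\mathrm{Irr}(b_i),A_i)\le|D_i|^2/81$.**

Write $L,b,A$ for $L_i,b_i,A_i$, and put $X=\mathrm{Irr}(b)$ and $m=|D_i|$. Section 6 applies with $H=R$.

Let $a\in A$ be the image of a $p'$-element $x\in R$, and put $M=L\langle x\rangle$. Each character in $X^a$ has $|M:L|$ extensions to $M$. By Lemma 5.1(a),(b), at most $|M[b]:L|=|M:L|/o(a)$ blocks of $M$ cover $b$. By minimality, each has at most $m$ characters. Hence
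$$|X^a|\le m/o(a).$$

Take the normal subgroup of $A$ given by (6.1), and call it $A^\circ$. For both $A^\circ$ and $A/A^\circ$, the sum of the reciprocals of the element orders is at most $24\tau(|A|)$, where $\tau$ is the divisor function. Using $o(a)\ge o(aA^\circ)$, we get
$$\sigma(X,A)\le24\tau(|A|)\,m\,|A^\circ|.$$
Using $\sigma(X,A)=\sum_{\chi\in X}|A_\chi|$, we also get
$$\sigma(X,A)\le|A:A^\circ|\,\sigma(X,A^\circ)\le24\tau(|A|)\,m\,|A:A^\circ|.$$
So $\sigma(X,A)\le24\tau(|A|)|A|^{1/2}m$. By Lemma 6.2 this is $O(m^{15/8})$. As $m\ge p$, the claim follows.

**Step 4. $G=R$.**

Suppose first that $K<G$. We claim that if $g\in G$ moves $s$ components, then
$$|\mathrm{Irr}(B_R)^g|\le|D_E|\,9^{-s}.\tag{7.1}$$
For $s=0$ this follows from minimality.

Let $s>0$, and number the components so that $L_1,\dots,L_s$ are moved. Put
$$N=L_1\cdots L_s,\qquad b_N=b_1\otimes\dots\otimes b_s,\qquad R_1=\bigcap_{i\le s}R[b_i].$$
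Let $c$ be a block of $R_1$ covered by $B_R$, and let $R_0$ be its stabilizer in $R$. After changing $g$ within $gR$, we may assume that $g$ stabilizes $c$.

A Sylow $p$-subgroup of $R_1/N$ lifts to the product of the other components. So Lemma 5.1(b) applies, and $c\cong b_N\otimes c'$ for a block $c'$ of a central $p'$-extension of $R_1/N$. Comparing the largest elementary divisors of the Cartan matrices shows that the defect groups of $c'$ have order $m'=\prod_{i>s}|D_i|$. By minimality, $k(c')\le m'$.

Thus the natural map $\mathrm{Irr}(c)\to\mathrm{Irr}(b_N)=\prod_{i\le s}\mathrm{Irr}(b_i)$ has fibres of size at most $m'$. Also $R_0/R_1\le\prod_{i\le s}A_i$. The Fong–Reynolds correspondence, Lemma 2.1 and Step 3 now give
$$|\mathrm{Irr}(B_R)^g|\le k_g(\mathrm{Irr}(c),R_0/R_1)\le m'\,k_g(\mathrm{Irr}(b_N),R_0/R_1)\le m'\prod_{i\le s}\frac{|D_i|}9.$$
The last inequality uses that every cycle has length at least $2$. This proves (7.1).

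By Lemma 2.1 and Step 2,
$$|\mathrm{Irr}(B_K)^g|\le k(K/R)\max_{y\in gK}|\mathrm{Irr}(B_R)^y|\le|K/R|_p|D_E|\,9^{-s}.$$
Lemma 2.2 gives $k(B)\le k(\mathrm{Irr}(B_K),G/K)\le|D|$, a contradiction.

So $G=K$. If $R<G$, then $k(B)\le k(B_R)k(G/R)\le|D|$ by minimality and Step 2. Hence $G=R$, that is, $G/E$ is a $p'$-group.

**Step 5. $t=1$.**

Otherwise put $N_1=L_1$ and $N_2=L_2\cdots L_t$. Both are normal in $G$. Let $\pi_i$ be multiplication of class functions by the indicator function of $\{g:g_p\in N_i\}$. This set is a union of $p$-sections, so $\pi_i$ preserves the span of $\mathrm{Irr}(B)$.

We claim that for $\chi\in\mathrm{Irr}(B)$, the function $\pi_1\chi$ has at most $|D\cap N_2|$ irreducible constituents.

Let $\theta\in\mathrm{Irr}(N_1)$ lie under $\chi$. It extends to $N_1\times P$ for $P\in\mathrm{Syl}_p(N_2)$. So the triple $(G_\theta,N_1,\theta)$ is isomorphic, by the usual construction with projective representations, to a triple $(G^*,N^*,\theta^*)$ with $N^*$ a central $p'$-group. We obtain a bijection $\psi\mapsto\psi^*$ from $\mathrm{Irr}(G\mid\theta)$ to $\mathrm{Irr}(G^*\mid\theta^*)$. Its linear extension commutes with multiplication by class functions of $G/N_1$. It therefore turns $\pi_1$ into multiplication by the indicator of the $p$-regular elements.

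Consequently the constituents of $\pi_1\chi$ correspond to characters in the block $B^*$ of $\chi^*$. A block is connected under non-orthogonality on $p$-regular elements, so every $\psi^*\in\mathrm{Irr}(B^*)$ comes from some $\psi\in\mathrm{Irr}(B)$. If $\psi$ lies over $\theta'\in\mathrm{Irr}(B_{N_2})$, then $\psi(1)_p=\theta(1)_p\theta'(1)_p$. Hence
$$|G^*|_p/\psi^*(1)_p=|N_2|_p/\theta'(1)_p\le|D\cap N_2|.$$
So the defect groups of $B^*$ have order at most $|D\cap N_2|$. Since $\mathfrak n(G^*)<\mathfrak n(G)$, the claim follows by minimality.

The same holds with the indices interchanged. Therefore $\pi_2\pi_1\chi$ has at most $|D\cap N_1||D\cap N_2|=|D|$ constituents. But $N_1\cap N_2$ is a $p'$-group, so $\pi_2\pi_1$ is multiplication by the indicator of the $p$-regular elements. If $\chi$ has height zero, every character of $B$ is then a constituent of $\pi_2\pi_1\chi$ [N1, Chapter 3]. So $k(B)\le|D|$, a contradiction.

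## 8. The almost quasisimple case

Now $L=E$ is quasisimple with $p'$-centre, $C_G(L)=Z$, and $G/L$ is a solvable $p'$-group. The block $b=B_L$ has defect group $D$. We use the notation of Section 6 with $H=G$.

### 8.1 Alternating groups and defining characteristic

If $L/Z(L)=A_n$, then $B$ is isomorphic to a block of $A_n$, of $S_n$, or of a double cover of one of them. Olsson proved the conjecture for these groups [O1, O2].

Let $L$ be of Lie type in characteristic $p$, so that $|D|=|L|_p$. Since $k(B)\le k(L)|\mathrm{Out}(L)|$, fact (F3) leaves only $L/Z(L)=\mathrm{PSL}_2(q)$ with $q=p^f$.

In that case $X=\mathrm{Irr}(b)$ has $(q+3)/2$ elements. The diagonal automorphism $\delta$ swaps two of them and fixes the others. Put $\Gamma=G/LZ\le\langle\delta\rangle\times C_f$ and $\Gamma_1=\Gamma\cap\langle\delta\rangle$. Then $k(X,\Gamma_1)\le q$, which settles the case $\Gamma=\Gamma_1$.

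Considering traces shows that an element of $\Gamma\setminus\Gamma_1$ fixes at most $\sqrt q+4$ classes of $\mathrm{SL}_2(q)$. It therefore fixes at most that many characters. If $\Gamma\ne\Gamma_1$, then
$$k(B)\le\frac1{|\Gamma|}\sum_{a,a'\in\Gamma}|X^a\cap X^{a'}|\le\frac q2+2f(\sqrt q+4)\le q.$$
So $L$ is of Lie type in characteristic different from $p$.

### 8.2 Small rank

Whenever $D$ is abelian and $z\in D$, let $b_z$ be the block of $C_L(z)$ with $(\langle z\rangle,b_z)\le(D,e)$. Since $\mathrm{Br}_D(B)e\ne0$, there is a $B$-subsection $(z,B_z)$ with $B_z$ covering $b_z$. Apply Lemma 5.1 to $C_L(z)\trianglelefteq C_G(z)$. It gives
$$l(B_z)\le l(b_z)\cdot\big(\text{the largest order of a solvable quotient of }\widetilde W_z\big).\tag{8.1}$$

Suppose $L$ has small rank. For Suzuki and Ree groups, $D$ is abelian of rank at most $2$, and the conjecture holds [S3]. Otherwise choose $z$ as in (6.2).

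The group $\mathbf C=C_{\mathbf G}(z)$ is connected reductive of rank at most $8$. For a semisimple $p'$-element $s$ of its dual, the Lusztig series $\mathcal E(\mathbf C^F,s)$ is a basic set for the corresponding union of blocks [Ge]. This series has bounded size, since it consists of the constituents of boundedly many Deligne–Lusztig characters of bounded norm. So $l(b_z)=O(1)$. By (8.1), $l(B_z)=O(1)$, and Theorem C gives a contradiction.

### 8.3 Large rank: reduction of the semisimple label

Let $s\in\mathbf G^{*F}$ be the semisimple $p'$-element labelling $\hat b$. Recall that $s$ is *quasi-isolated* if $C_{\mathbf G^*}(s)$ lies in no proper Levi subgroup.

**Claim.** *In type A we have $s=1$. In the other types $s$ is quasi-isolated.*

Suppose not. In type A put $\mathbf M^*=C^\circ_{\mathbf G^*}(s)$. In the other types let $\mathbf M^*$ be the smallest Levi subgroup containing $C_{\mathbf G^*}(s)$. In both cases $\mathbf M^*$ is a proper $F$-stable Levi subgroup. Let $\mathbf M\le\mathbf G$ be dual to it, and let $e_s^{\mathbf G}$ and $e_s^{\mathbf M}$ be the sums of the block idempotents labelled by $s$.

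In type A put $N=N_{\hat L}(\mathbf M,e_s^{\mathbf M})$, and otherwise put $N=\mathbf M^F$. Then $N/\mathbf M^F$ is a cyclic $p'$-group. For a parabolic subgroup $\mathbf P$ with Levi complement $\mathbf M$, let $\mathbf Y_{\mathbf P}$ be the Deligne–Lusztig variety, and put
$$\mathcal U=H_c^{\dim \mathbf Y_{\mathbf P}}(\mathbf Y_{\mathbf P},\mathcal O)\,e_s^{\mathbf M}.$$
We use two results from [BR] and [BDR, Theorems 1.1 and 1.3].

* Up to isomorphism, the $(\hat L,\mathbf M^F)$-bimodule $\mathcal U$ is independent of $\mathbf P$.
* It extends to an $(\hat L,N)$-bimodule $\mathcal U'$ that induces a Morita equivalence between $\mathcal O\hat Le_s^{\mathbf G}$ and $\mathcal ONe_s^{\mathbf M}$.

An element of $G$ induces an automorphism $\alpha$ of $\hat L$ fixing $\hat b$, and hence fixing $e_s^{\mathbf G}$. This automorphism comes from a bijective endomorphism of $\mathbf G$ commuting with $F$. As $\mathbf M^*$ is canonically determined by $s$, duality shows that $\alpha$ preserves the $\hat L$-class of $(\mathbf M,e_s^{\mathbf M})$. After composing with an inner automorphism, we may assume that $\alpha$ fixes this pair.

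Then $\alpha$ maps $\mathbf Y_{\mathbf P}$ to $\mathbf Y_{\alpha(\mathbf P)}$ and induces an isomorphism on cohomology. So twisting both actions by $\alpha$ preserves the isomorphism class of $\hat b\,\mathcal U$. Now
$$\hat b\,\mathcal U\otimes_{\mathcal O\mathbf M^F}\mathcal ON\cong\bigoplus_{\lambda\in\mathrm{Irr}(N/\mathbf M^F)}\hat b\,\mathcal U'\otimes\lambda,$$
and the summands are indecomposable. By the Krull–Schmidt theorem, the $\alpha$-twist of $\hat b\,\mathcal U'$ is isomorphic to some $\hat b\,\mathcal U'\otimes\lambda$. Under the Morita equivalence, $\alpha$ therefore corresponds to an automorphism $y\mapsto\lambda'(y)\alpha(y)$ of a block of $\mathcal ON$, with $\lambda'\in\mathrm{Irr}(N/\mathbf M^F)$.

Let $\mu$ be the group of $|N:\mathbf M^F|$-th roots of unity. Identify that block with the corresponding block of $\mu\times N$ over the natural character of $\mu$. The automorphism is then induced by the group automorphism $(\zeta,y)\mapsto(\zeta\lambda'(y),\alpha(y))$.

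The left and right actions of $Z(\hat L)$ on $\mathcal U$ agree, so we may factor out $Z(\hat L)_p$. We obtain a Morita bimodule $\mathcal M$ between $\mathcal OLb$ and a block $c$ of $\mu\times N/Z(\hat L)_p$, with the same stability property.

The endomorphism algebra of the progenerator $\mathcal OG\otimes_{\mathcal OL}\mathcal M$ of $\mathcal OGb$ is then a crossed product of $c$ with $G/L$. It satisfies the hypothesis of Lemma 5.2. So $B$ is Morita equivalent to a block of a group $G_1$ with $\mathfrak n(G_1)=\mathfrak n(N)<\mathfrak n(G)$. This contradicts minimality and proves the claim.

We finish by considering the size of the integer $w$ of Lemma 6.1. Logarithms are natural.

### 8.4 The case $w\le\frac19\log p$

Here $w<p$, so $D^+=T$ and $D$ is abelian. We will find $z\in D$ with $l(B_z)\le54^w$. Since $2\cdot54^{2w}\le e^{9w}\le p$, Theorem C then gives a contradiction.

First suppose that $p$ divides $|I:\Omega|$. Then $\hat L=\mathrm{SL}_n^\epsilon(q)$ and $p\mid q-\epsilon$. By the claim, $\hat b$ is the principal block, and $w=n$. So $p>n^2$ and $Z(\hat L)_p=1$. Choose $z\in D$ of order $p$ with distinct nontrivial eigenvalues. Its centralizer in $L$ is abelian, so $l(b_z)=1$. An automorphism of $U$ that fixes $z$ and all the lines of Lemma 6.1(c) is trivial. So $\widetilde W_z$ embeds in $S_w$. By (8.1) and (F2), $l(B_z)\le3^w$.

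Otherwise $D\cong\hat D=T$. Take $z=z_1\cdots z_w$ with $z_j\in T_j$ of order $p$. Consider any $p'$-group of automorphisms of $T$ that fixes $z$ and is induced by $I$ or by $\mathrm{Aut}(\hat L)$. It permutes the $z_j$ faithfully. So each application of Lemma 5.1(c),(d) below costs a factor of at most $3^w$.

We have $C_I(z)=I(V_0)\times Y$, where $Y=\prod_i\mathrm{GL}_{n_i}^{\epsilon_i}(q_i)$ and $p\mid q_i-\epsilon_i$. Let $Y_0=O^{p'}(Y)$ be the subgroup on which all the determinants are $p$-elements. Then $T\le Y_0\le\Omega$. The derived group of $Y_0$ is perfect, has trivial multiplier and has odd index. So $Y_0$ lifts uniquely to $\hat L$.

Let $H_0$ be the preimage of $I(V_0)\cap\Omega$ in $\hat L$. Then $H_0\times Y_0$ is normal in $C_{\hat L}(z)$, with abelian $p'$-quotient. The lift of $b_z$ covers a block $b_0\otimes c_0$ of $H_0\times Y_0$ with defect group $T$, where $b_0$ has defect zero. Let $c$ be a block of $Y$ covering $c_0$; it also has defect group $T$.

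Since $p\mid q_i-\epsilon_i$, the blocks of $Y$ correspond to the classes of semisimple $p'$-elements [FS]. Suppose that the element labelling $c$ has centralizer $\prod_j\mathrm{GL}^{\pm}_{m_j}(q'_j)$. Then the Sylow $p$-subgroups of this centralizer are defect groups of $c$, and $l(c)$ is the product of the numbers of partitions of the $m_j$. Comparing ranks gives $\sum m_j\le w$, so $l(c)\le2^w$. Therefore
$$l(B_z)\le3^w\,l(b_z)\le9^w\,l(c_0)\le27^w\,l(c)\le54^w,$$
as required.

### 8.5 The case $w>\frac19\log p$

By Lemmas 5.1(d) and 6.2,
$$k(B)\le48(3^wp)^4k(b)\le e^{O(w)}k(b).\tag{8.2}$$

Let $c$ be a unipotent block of weight $v$ of $\mathrm{GL}_n^\pm(q)$, $\mathrm{Sp}_{2n}(q)$, $\mathrm{SO}_{2n+1}(q)$, or $\mathrm{SO}^\pm_{2n}(q)$ with $n\ge4$. Its defect group $D_c$ is $C_m\wr P$, where $m\ge p$ is a power of $p$ and $P\in\mathrm{Syl}_p(S_v)$. The formulas of Olsson [O1, Proposition 6] and Malle [Ma, §5] show that $k(c)$ is at most twice the coefficient of $x^v$ in
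$$\prod_{i\ge0}\prod_{j\ge1}(1-x^{jp^i})^{-m}.$$
For $0<x\le\frac12$ this product is at most $e^{4mx}$. For $v\ge1$, evaluating at $x=\min(v,m)/(2m)$ gives
$$\frac{k(c)}{|D_c|}\le2\left(\frac{15}{\min(v,p)}\right)^{v}.\tag{8.3}$$
In particular, $k(c)/|D_c|=O(1)$ for all $v\ge0$.

*Type A.* Let $c$ be a unipotent block of $I=\mathrm{GL}_n^\epsilon(q)$ covering $\hat b$. Its weight is $w$. Let $\Lambda$ be the Sylow $p$-subgroup of $\mathrm{Irr}(I/\hat L)$, and put $h=\gcd(n,q-\epsilon)_p$. Then $|D|=|D_c|/(h|\Lambda|)$. Also $h\le w$, because $h>1$ forces $w=n$.

The characters in $c$ are labelled by $p$-elements. So a linear character of $I$ that stabilizes one of them lies in $\Lambda$. It is also trivial on $Z(I)$, so its order divides $h$. Hence the $\Lambda$-orbits on $\mathrm{Irr}(c)$ have length at least $|\Lambda|/h$, and each orbit lies over at most $h$ characters of $\hat L$. Thus
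$$k(b)/|D|\le k(\hat b)/|D|\le w^3\,k(c)/|D_c|.$$

*Types B, C and D.* Here $D\cong\hat D$ and $s$ is quasi-isolated. By [Bo], $C_{\mathbf G^*}(s)$ has at most four connected components. Up to an isogeny of $2$-power degree, $C^\circ_{\mathbf G^*}(s)$ is a product of at most three general linear, symplectic or special orthogonal groups.

Enguehard's theorem [En] applies, since $p$ is large. It provides a reductive group $\mathbf G(s)$ dual to $C_{\mathbf G^*}(s)$, and a block of $\mathbf G(s)^F$ with the same number of characters and the same defect group as $\hat b$. This block covers a unipotent block of $\mathbf G(s)^{\circ F}$. The isogenies above preserve the character numbers and defect groups of unipotent blocks [CE, Chapter 17].

Hence $k(b)\le4\prod k(c_i)$ and $D\cong\prod D_{c_i}$, for at most three unipotent blocks $c_i$ of general linear, unitary, symplectic or special orthogonal groups. By Lemma 6.1(b), the ranks of the maximal abelian normal subgroups of the $D_{c_i}$ sum to $w$. So one $c_i$ has weight at least $w/3$. The others satisfy $k(c_i)=O(|D_{c_i}|)$. This follows from (8.3), or from minimality for orthogonal factors of dimension at most $6$.

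In every type, (8.2) and (8.3) now give
$$\frac{k(B)}{|D|}\le e^{O(w)}\left(\frac{45}{\min(w,p)}\right)^{w/3}.$$
Since $\min(w,p)>\frac19\log p$, the right side is less than $1$ for large $p$. This final contradiction proves Theorem A. ∎
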